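\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}{Definition}
\theoremstyle{remark}
\newtheorem{Rem}{Remark}

\def\IQ{\mathbb Q}
\def\IR{\mathbb R}
\def\bdy{\partial}
\def\eps{\varepsilon}
\DeclareMathOperator{\Int}{int}

\begin{document}

\title{Lefschetz fibrations and symplectic fillings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every weak symplectic filling of a contact 3-manifold is, up to
deformation, the union of a positive allowable Lefschetz fibration and a
thickened surface $\Sigma\times D^2$. As a result, weak, strong and exact
fillability are each characterized by factorizations into positive Dehn twists.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

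By the work of Loi and Piergallini \cite{lp}, Akbulut and Ozbagci \cite{ao} and
Giroux \cite{g1}, Stein fillings are described by products of positive Dehn
twists. Exact, strong and weak fillability define successively larger classes
of contact manifolds \cite{bo,gh,e1}. For these classes a description by
monodromy is known when the pages are planar, where all four notions agree
\cite{w1,nw}. Etnyre and Van Horn-Morris ask for one in general
\cite[Question 6.6]{ev}.

We show that the difference between a weak filling and a Stein filling is a
single surface. Every weak filling is deformation equivalent to
$$ PALF\ \cup\ (\Sigma\times D^2), $$
where $\Sigma$ is a symplectic surface bounded by a transverse link
(Theorem~\ref{main}). The boundary of the PALF has an explicit open book. This
gives necessary and sufficient conditions for weak, strong and exact
fillability in terms of positive Dehn twists, with no restriction on the genus
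(Theorem~\ref{criterion}). The three conditions differ only in homology:
strong fillability means that $\bdy\Sigma$ can be taken rationally
null-homologous, and exact fillability means that $\Sigma$ can. Like the
criterion for Stein fillability, these conditions allow positive
stabilizations, so they are not decision procedures.

The surface comes from the method of Donaldson \cite{d1}. Presas \cite{pr} and
Mohsen \cite{mo} made Donaldson's hypersurfaces transverse to a contact
boundary, and Presas proved a hyperplane theorem for their relative homology.
In a closed manifold, Giroux \cite{g2} proved that the complement of such a
hypersurface is Weinstein. We follow his strategy. The new steps are to control
the Liouville flow near the boundary, in particular at the corner where the
hypersurface meets it, and to identify the contact manifold that appears at
infinity. The first step works in every dimension. It shows, for instance, that
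after a deformation near the boundary any Liouville domain has a symplectic
hypersurface with Weinstein complement (Theorem~\ref{weinstein}).

\section{Preliminaries}

\subsection{Fillings}

Contact structures are positive and cooriented. Let $(Y,\xi=\ker\alpha)$ be a
closed contact 3-manifold, nonempty but possibly disconnected. A compact
connected symplectic manifold $(X,\omega)$ with oriented boundary $Y$ is a
{\em weak filling} if $\alpha\wedge\omega>0$ on $Y$. It is {\em strong} if
$\omega$ has a primitive near $Y$ which restricts to a contact form for $\xi$,
and {\em exact} if such a primitive exists on all of $X$. Two weak fillings are
{\em deformation equivalent} if they are joined by a smooth family of weak
fillings. The contact structure may vary in the family; by Gray's theorem it
only changes by isotopy. We recall an observation of Eliashberg \cite{e2}.

\begin{Lem}\label{collar}
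A weak filling whose symplectic form is exact near $Y$ (respectively, on $X$)
can be enlarged by a collar to a strong (respectively, exact) filling.
\end{Lem}

\begin{proof}
Let $\lambda$ be the primitive. Attach $[0,T]\times Y$ with the symplectic form
$d(\lambda|_Y+x\alpha)$. The two primitives agree on $TY$, so they can be
patched. For large $T$ the form $\lambda|_Y+T\alpha$ defines a contact
structure isotopic to $\xi$.
\end{proof}

A {\em Weinstein domain} is an exact filling whose Liouville vector field is
gradient-like for a Morse function having the boundary as a regular level. Every
Weinstein domain is homotopic to a Stein domain \cite{ce}.

\subsection{Open books and Lefschetz fibrations}

We write $D(c)$ for the right-handed Dehn twist about $c$. The monodromy of an
open book is the first return map of a flow which is positively transverse to
the pages and meridional near the binding. As in \cite{ao}, a PALF is a
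Lefschetz fibration over $D^2$ whose fiber has boundary and whose vanishing
cycles are homologically nontrivial. A {\em positive factorization} is a product
of twists $D(c)$ about homologically nontrivial curves.

The next theorem combines \cite{lp,ao,pl} with the Giroux correspondence
\cite{g1,bhh}, which says that any two open books supporting the same contact
structure have isotopic positive stabilizations.

\begin{Thm}\label{stein}
Let the open book $(F,\Phi)$ support $(M,\zeta)$. A positive factorization of
the monodromy of a positive stabilization of $(F,\Phi)$ defines a PALF which is
a Stein filling of $(M,\zeta)$. The underlying manifold of every Stein filling
of $(M,\zeta)$ arises in this way.
\end{Thm}

\subsection{Asymptotically holomorphic sections}\label{ah}

Let $(X^{2n},\omega)$, $n\geq2$, be compact with boundary $Y$ and with
$[\omega/2\pi]$ integral. We regard $X$ as a domain in a slightly larger open
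symplectic manifold. Fix a compatible almost complex structure $J$, with metric
$g$, and a Hermitian line bundle $E$ with a connection of curvature $-i\omega$.
Norms are taken in the metric $kg$. {\em Uniform} means independent of $k$, and
$c,C$ denote uniform positive constants.

Sections $s=s_k$ of $E^k$ are {\em asymptotically holomorphic} if
$|\nabla^js|\leq C$ for $j\leq3$ and $|\nabla^j\bar\bdy s|\leq Ck^{-1/2}$ for
$j\leq2$. A sequence of sections $T$ is {\em uniformly transverse} if, for some
uniform $\eta>0$, the derivative $\nabla T$ has a right inverse of norm at most
$1/\eta$ wherever $|T|\leq\eta$.

\begin{Thm}\label{transverse}
For large $k$, asymptotically holomorphic sections of $E^k$ can be changed by
arbitrarily small asymptotically holomorphic sections so as to have either one
of the following properties.
\begin{itemize}
\item[(1)] {\rm (Donaldson \cite{d1}, Auroux \cite{au}; see \cite{pr} for
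compact domains.)} They are uniformly transverse on $X$.
\item[(2)] {\rm (Mohsen \cite{mo}.)} They are uniformly transverse at the points
of $Y$, with $\nabla s$ restricted to $TY\cap J(TY)$.
\end{itemize}
\end{Thm}

Both properties are $C^1$-open, so we can achieve one and then the other.

\section{Grafting}

\subsection{The contact manifold}

Let $L\subset(Y,\xi)$ be a framed, positively transverse link. Choose a
neighborhood $L\times D$, where $D=\{r<r_0\}$, with coordinates
$(\theta,re^{i\mu})$ which induce the framing, and a contact form $\alpha$ equal
to $d\theta+r^2d\mu$ there. Let $\Sigma$ be a compact oriented surface without
closed components, with $\bdy\Sigma$ identified with $L$.

Put $y=r^2$. Glue $\Sigma\times S^1$ to $Y-L$ by letting $y$ continue to negative
values, so that $(y,\theta)$ are collar coordinates on $\Sigma$ and $\mu$ is the
coordinate on $S^1$. Extend $y$ to a function on $\Sigma$ which is negative in the
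interior, and extend $d\theta$ to a 1-form $\sigma$ with $d(\sigma/(-y))>0$ on
$\Int\Sigma$. This is possible because every component of $\Sigma$ has boundary.
Then $\sigma+y\,d\mu$ is a contact form which extends $\alpha$.

\begin{Def}
The resulting closed contact manifold $Y(L,\Sigma)$ is the {\em graft} of
$\Sigma$ onto $(Y,\xi)$ along $L$.
\end{Def}

The choice of $(\sigma,y)$ is immaterial: we can fix $y$ by rescaling, and the
condition on $\sigma$ is then convex. The choice of coordinates is also
immaterial, by Lemma~\ref{connected} below. In the language of \cite{mnw},
$\Sigma\times S^1$ is a Giroux domain, and $Y$ is recovered by removing it and
blowing down.

\subsection{The open book}\label{ob}

Let $(P,\phi)$ be an open book, and let $a_1,\dots,a_m$ be some, but not all, of
the boundary components of $P$. Capping them with disks gives an open book
$(\bar P,\bar\phi)$, which supports a contact manifold $(Y,\xi)$. The centers of
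the disks trace out a transverse link $L$, framed by the disks.

Let $\Sigma$ have boundary components $b_1,\dots,b_m$. Join $a_i$ to $b_i$ by a
pair of pants, and call the third boundary curve of the pants $\delta_i$. This
gives a surface and a mapping class
$$ F=P\cup(\mbox{pants})\cup\Sigma,\qquad
\Phi=\phi\,\prod_{i=1}^m D(\delta_i)\,D(a_i)^{-1}D(b_i)^{-1}. $$
We call $(F,\Phi)$ a {\em grafted open book} over $(\bar P,\bar\phi)$.

\begin{Prop}\label{openbook}
The open book $(F,\Phi)$ supports $Y(L,\Sigma)$. Every framed transverse link in
a connected contact 3-manifold arises from some $(P,\phi)$.
\end{Prop}

\begin{proof}
Choose a Thurston--Winkelnkemper form for $(\bar P,\bar\phi)$ which equals
$d\theta+r^2d\mu$ near $L$, where $\theta$ is the page angle. On the collar of
$\bdy\Sigma\times S^1$ put $x=-y$ and $\nu=-\mu$. After multiplication by a
positive function on $\Sigma$, the contact form of the graft is
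$f(x)\,d\nu+g(x)\,d\theta$ on this collar. We can arrange that $f'\geq0\geq g'$,
that $(f,g)=(x,1)$ near $x=0$, that $f'=-g'$ on a middle interval, and that $f$
is constant from the end of the collar onwards. The Reeb field on the collar is
a positive multiple of $f'\bdy_\theta-g'\bdy_\nu$. It turns from $\bdy_\theta$,
through $\bdy_\theta+\bdy_\nu$, to $\bdy_\nu$.

Let $\chi(x)$ increase from $0$ to $1$ inside the middle interval, with
$\chi'>0$ where $\chi=1/2$. Put
$$ \Psi=(1-\chi)e^{i\theta}+\chi e^{i\nu}. $$
On the middle interval, $w=e^{-i\theta}\Psi$ is constant along Reeb orbits, so it
is a function on the annulus of orbits. It has a single zero, at $\chi=1/2$ and
$\nu-\theta=\pi$. Near this zero it is a coordinate which is positive for the
area form $f'dx\wedge d(\nu-\theta)$. Hence $\arg\Psi$ extends the page angle to
an open book on $Y(L,\Sigma)$ with one new binding component for each $i$. The
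Reeb field is positively tangent to the binding and positively transverse to the
pages, so this open book supports the contact structure.

Over the middle interval a page meets each orbit other than the binding once.
This part of the page is a pair of pants, and so the page is $F$. The Reeb return
map is $\phi$ on $P$, and it is the identity on $\Sigma$ and on the pants. The
annulus between $P$ and the pants is oriented by $dx\wedge d\nu$, and the return
map adds $-2\pi g'/f'$ to $\nu$. This angle goes from $0$ to $2\pi$ as $x$
increases, which gives $D(a_i)^{-1}$. The symmetry
$(x,\nu,\theta)\mapsto(-x,\theta,\nu)$ gives $D(b_i)^{-1}$ on the other side.
Near the new binding we must change the flow to a meridional one. This adds to
$\arg w$ an angle which goes from $2\pi$ to $0$ as $|w|$ increases, and gives
$D(\delta_i)$.

For the second statement, make $L$ part of the binding of a supporting open book
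\cite{bev}. Replace each component by a $C^1$-close curve which winds once around
it. The new link is transversely isotopic to $L$, and each of its components
meets each page once, positively. So it comes from a lift $\phi$ of the
monodromy, and multiplying $\phi$ by powers of the $D(a_i)$ realizes any framing.
The choice of supporting contact form does not matter here. The usual homotopy
between two such forms adds a large multiple of $d\theta$, cut off near the
binding, and then interpolates linearly. Both steps preserve positivity on the
link.
\end{proof}

\subsection{Closing up a filling}

Let $V$ be the union of $[0,1)\times Y$ and $\Sigma\times D$, glued along
$[0,1)\times L\times D$ by a collar of $\bdy\Sigma$. It is oriented so that
$\bdy V=Y$. Only its germ along $Y\cup\Sigma$ will matter. Let $u$ be the collar
coordinate, extended over $\Sigma\times D$ as a function on $\Sigma$ which is at
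least $1$ outside the collar.

Choose a nonincreasing function $\kappa(r)$ equal to $1$ near $0$ and to $0$ near
$r_0$. Choose a nondecreasing function $\varrho(r)$ equal to $r$ near $0$ and
constant near $r_0$. Extend both to $V$ by constants, and put
$\rho_V=-\log(u\varrho)$.

\begin{Def}
A form $\lambda=\gamma/u-\kappa\,d\mu$, where $\gamma$ is a smooth 1-form on $V$,
is {\em admissible} if
\begin{itemize}
\item[(A1)] $\gamma|_{TY}$ is joined to $\alpha$ by a path of contact forms which
are positive on $L$;
\item[(A2)] along $\Int\Sigma$, the form $d\lambda$ is positive on $T\Sigma$ and
$d\lambda\wedge d\lambda>0$.
\end{itemize}
\end{Def}

Condition (A2) makes sense because $d\lambda$ extends smoothly over
$\Int\Sigma$.

\begin{Lem}\label{end}
Let $\lambda$ be admissible, and let $\rho-\rho_V$ be smooth on $V$. Then there is
a neighborhood of $Y\cup\Sigma$ in which $d\lambda$ is symplectic off $Y$, and
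$$ \Theta=d\rho\wedge\lambda\wedge d\lambda>0 $$
off $Y\cup\Sigma$. One neighborhood serves for any compact family of such pairs
$(\lambda,\rho)$.
\end{Lem}

\begin{proof}
Multiplying $u$ and $\gamma$ by the same positive function, we may assume that
$\rho=-\log(u\varrho)$. Put $\psi=d\gamma-u\,d\kappa\wedge d\mu$. The form
$$ u^2d\lambda=-du\wedge\gamma+u\psi $$
is smooth on $V$. By (A1), $Q=-du\wedge\gamma\wedge\psi$ is positive near $Y$.
Since $u^3d\lambda\wedge d\lambda=2Q+O(u)$, the first claim follows from this and
(A2).

Near $Y$ and away from $\Sigma$ we have $u^3\Theta=Q+O(u)>0$. Near $\Sigma$ we
have $\varrho=r$ and $\kappa=1$. With $\Delta=r\,dr\wedge d\mu$, expanding gives
$$ u^3r^2\,\Theta=u\,\Delta\wedge(u^2d\lambda)+r^2Q+O(ur). $$
The form $\Delta\wedge(u^2d\lambda)$ is positive along $\Int\Sigma$ by (A2), and
along $L$ because $\gamma$ is positive on $L$. For small $r$ the first term
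therefore dominates the last. The middle term is positive near $Y$, and away from
$Y$ it is also dominated by the first. All these estimates are uniform in compact
families.
\end{proof}

Thus for large $N$ the level $\{\rho=N\}$ is a closed hypersurface of contact
type, and the Liouville field points towards $Y\cup\Sigma$.

\begin{Lem}\label{connected}
The admissible forms are path connected. For $(\lambda,\rho)$ as in
Lemma~\ref{end} and $N$ large, $\{\rho=N\}$ is contactomorphic to $Y(L,\Sigma)$.
\end{Lem}

\begin{proof}
Let $\gamma_0,\gamma_1$ define admissible forms, and join their restrictions to
$TY$ by contact forms $\alpha_v$ which are positive on $L$. After rescaling
$\alpha_v$ by positive functions, the form
$\alpha_v-(1-v)\alpha_0-v\alpha_1$ vanishes on $TL$. Multiply it by a cutoff
function of $u$ and add it to $(1-v)\gamma_0+v\gamma_1$. The added term vanishes
on $T\Sigma$, so the resulting forms $\lambda_v$ satisfy (A1) and the first half
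of (A2). The second half holds near $L$, because $Q>0$ there.

Adding $K\kappa r^2d\mu$ to $\lambda_v$ preserves these properties for every
$K\geq0$. Along $\Sigma$ it increases $d\lambda_v\wedge d\lambda_v$ by
$4K\Delta\wedge d\lambda_v$. We get an admissible path by first making $K$ large,
then varying $v$, and then returning $K$ to zero.

The functions $\rho$ form a convex set. By Lemma~\ref{end} and Gray's theorem, it
now suffices to compute one example. Choose $\sigma$ equal to $d\theta$ on the
collar of $\bdy\Sigma$, with $d(\sigma/u)>0$. Let $\lambda_V$ be the admissible
form given by $\gamma=\alpha$ on $[0,1)\times Y$ and by $\gamma=\sigma+r^2d\mu$ on
$\Sigma\times D$. On the level $u\varrho=\eps$, the form $u\lambda_V$ equals
$\alpha$ outside $\Sigma\times D$. Inside it equals
$$ \sigma+y\,d\mu,\qquad y=r^2-\eps\kappa(r)/\varrho(r). $$
The function $y$ increases strictly with $r$. It equals $r^2$ near $r_0$, and it
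vanishes at $r=\eps^{1/3}$, $u=\eps^{2/3}$. So the part $y>0$ is $Y-L$ and the
part $y\leq0$ is $\Sigma\times S^1$, with the contact form of the graft.
\end{proof}

Now let $W$ be an exact filling of $Y(L,\Sigma)$. The region
$\{u\varrho\leq\eps,\ u\geq\eps'\}$, with $\eps'\ll\eps$ and with the form
$d\lambda_V$, has $Y(L,\Sigma)$ as its concave boundary. Scale down the Liouville
form of $W$, insert a piece of the symplectization, and glue this region on. We
call the result the {\em closure} $\widehat W$. Smoothly,
$$ \widehat W=W\cup_{\Sigma\times S^1}(\Sigma\times D^2). $$
This is a version of the cobordisms constructed in \cite{w2,mnw,lvw}.

\begin{Prop}\label{closure}
The closure $\widehat W$ is a weak filling of $(Y,\xi)$, and its symplectic class
is $2\pi\,PD[\Sigma]$.
\end{Prop}

\begin{proof}
On the boundary $u=\eps'$ the symplectic form is
$d\alpha/\eps'-d\kappa\wedge d\mu$, which is positive on $\xi$ for small $\eps'$.
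On $\widehat W-\Sigma$ it has a primitive $\lambda$ such that
$\lambda+\kappa\,d\mu$ extends smoothly over $\Sigma$. So its class is that of
$-d\kappa\wedge d\mu$, which is $2\pi$ times a Thom form of $\Sigma$.
\end{proof}

\section{Weinstein complements}

We use the notation of Section~\ref{ah}, and write $d^cf=-df\circ J$. Assume that
$Y$ is strictly $J$-convex. Then $Y$ has a defining function $t\leq0$ such that
$dt\neq0$ and $dd^ct$ tames $J$ on a collar $\{t\geq-\delta\}$. Put
$\xi=\ker dt\cap\ker d^ct$ on this collar.

Every strong filling admits such a $J$. So does every 4-dimensional weak filling:
any compatible $J$ which preserves the contact planes will do.

For a section $s$ of $E^k$, define real 1-forms $p,q,e$ off its zero set by
$$ \nabla s=-(p+iq)\,s,\qquad e=q+p\circ J. $$
Then $p=-d\log|s|$ and $dq=k\omega$. Moreover
\begin{equation}\label{pq}
e=-2\,\mathrm{Im}\,(\bar\bdy s/s),\qquad
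\mathrm{Re}\,(\bdy s/s)=-p-\tfrac12\,e\circ J .
\end{equation}

\begin{Thm}\label{weinstein}
For large $k$ there are a section $s$ of $E^k$, with zero set $\Sigma$, and a
convex nondecreasing function $h$ of $t$, supported in the collar, with the
following properties.
\begin{itemize}
\item[(1)] The section vanishes transversally. The hypersurface $\Sigma$ is
symplectic, and it is transverse to $\xi$ along $Y$.
\item[(2)] The function $h+\log(-t)$ is smooth near $Y$, and
$\Omega=k\omega+dd^ch$ tames $J$ on $\Int X$.
\item[(3)] The function $\rho=h-\log|s|$ is an exhausting Morse function on
$\Int X-\Sigma$ with finitely many critical points.
\item[(4)] There is a function $f$, compactly supported in $\Int X-\Sigma$, such
that the Liouville field of the primitive $\lambda=q+d^ch-df$ of $\Omega$ is
gradient-like for $\rho$.
\item[(5)] If $n=2$, then $\Omega$ is positive on $T\Sigma$, and so is
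$dt\wedge d^ct$ along $\bdy\Sigma$.
\end{itemize}
In particular $\{\rho\leq N\}$ is a Weinstein domain for all large $N$.
\end{Thm}

The slope of $h$ will first rise slowly to a large constant, and then blow up in a
thin layer along $Y$. The slow part hardly changes the symplectic form, but it
changes the critical points of $\rho$. To control them we need a twisted form of
the ``extra uniform transversality'' lemma of \cite{g2}, which is the case $a=0$
of the following.

\begin{Lem}\label{twisted}
Let $a$ be a fixed smooth $(1,0)$-form. For large $k$, asymptotically holomorphic
sections $s$ can be changed by arbitrarily small asymptotically holomorphic
sections so that $T=\bdy s-\sqrt k\,a\otimes s$ is uniformly transverse on $X$.
\end{Lem}

\begin{proof}
The form $\sqrt k\,a$ is uniformly bounded, and its derivatives are
$O(k^{-1/2})$. Take Darboux coordinates $z$ for $k\omega$ at a point $x$, adapted
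to $J(x)$. Let $s_x$ be Donaldson's peak section, which equals $e^{-|z|^2/4}$ in
the radial gauge, and write $s=\varphi s_x$. On a ball of fixed radius, $\varphi$
is within $O(k^{-1/2})$ of a uniformly bounded holomorphic function in $C^2$. Up
to an error $O(k^{-1/2})$ in $C^1$,
$$ T=\sum_j v_j\,dz_j\otimes s_x,\qquad
v_j=\frac{\bdy\varphi}{\bdy z_j}-\Bigl(a_j+\frac{\bar z_j}{2}\Bigr)\varphi , $$
where the constants $a_j$ are the components of $\sqrt k\,a$ at $x$.

Subtracting $(\sum w_iz_i)s_x$ from $s$ replaces $v$ by $v-M(z)w$, where
$$ M_{ji}=\delta_{ji}-(a_j+\bar z_j/2)\,z_i . $$
The $a_j$ are uniformly bounded. Hence $\|M-I\|\leq1/2$ on a ball of uniform
radius, even when $z$ and $\bar z$ are treated as independent complex variables.
On a smaller ball of uniform radius, $M^{-1}v$ is therefore approximated in $C^1$
within $\eps+O(k^{-1/2})$ by real polynomial maps of degree $O(\log(1/\eps))$.

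For such maps the real quantitative Sard theorem applies (\cite{d2,mo}; it is used
in this form in \cite{g2}). For small $\eps>0$ and large $k$, it gives $w$ with
$|w|\leq\eps$ such that $M^{-1}v-w$ is $\eps(\log(1/\eps))^{-d}$-transverse on a
ball of uniform radius, where $d$ is uniform. The perturbed $T$ is then transverse
there by a uniform multiple of this amount.

The perturbation and its effect on $T$ are bounded by $C\eps$, with Gaussian decay
away from $x$. These are the local estimates required by Donaldson's globalization
\cite{d1,au}, which gives the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{weinstein}]
Put $\tau=\sqrt k\,t$ and $\beta=d^c\tau$. On the collar, $|d\tau|$ is bounded
above and below by uniform positive constants.

\medskip

{\em Step 1: the choice of $s$ and $h$.}

\medskip

Theorem~\ref{transverse} and the bound on $\nabla^2s$ give sections $s$ and
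uniform constants $R,\eta,\ell>0$ such that $|s|,|\nabla s|\leq R$ and
\begin{align}
|s|\leq\eta\ &\Longrightarrow\ |\nabla s|\geq\eta &&\mbox{on } X,\label{t1}\\
|s|\leq\eta\ &\Longrightarrow\ \bigl|\nabla s|_\xi\bigr|\geq\eta
&&\mbox{on the {\em layer} } \{\tau\geq-\ell\}.\label{t2}
\end{align}
We choose the constants so that these statements survive all sufficiently small
perturbations of $s$. Next fix $A\geq1$ with $A|d\tau|\geq2R/\eta$ on the collar.

Let $\chi(t)$ be nondecreasing, zero near $-\delta$, and equal to $1$ for
$t\geq-\delta/2$. Let $h_0(\tau)$ vanish off the collar and satisfy
$h_0'=A\chi(t)$, where primes denote derivatives in $\tau$. The form $2\bdy h_0$ is
$\sqrt k$ times a fixed form. By Lemma~\ref{twisted} we may perturb $s$, keeping
the statements above, so that
$$ T=\bdy s-2\,\bdy h_0\otimes s $$
is uniformly transverse.

Finally, let $h_1(\tau)$ be a convex function, independent of $k$, which vanishes
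for $\tau\leq-\ell$ and equals $-\log(-\tau)$ plus a constant near $0$. Put
$h=h_0+h_1$. On the layer,
\begin{equation}\label{h}
h'\geq A,\qquad 0\leq h''\leq C(h')^2 .
\end{equation}
In the formula
$$ \Omega=k\omega+h'\,d\beta+h''\,d\tau\wedge\beta $$
the last two terms are nonnegative on complex lines. This proves (2), and $\rho$
is clearly exhausting.

By \eqref{t1}, the tangent spaces of $\Sigma$ are within $O(k^{-1/2})$ of complex
subspaces. By \eqref{t2} they are uniformly transverse to $\xi$ on the layer. This
proves (1). For $n=2$ it also shows that $k\omega$, $d\beta$ and
$d\tau\wedge\beta$ are all positive on $T\Sigma$ in the layer. Off the layer
$\Omega=k\omega+O(k^{-1/2})$. This proves (5).

For the moment take $f=0$. By \eqref{pq},
\begin{equation}\label{err}
\lambda=d^c\rho+e,\qquad |e|\leq Ck^{-1/2}/|s| .
\end{equation}
Let $Z$ be the Liouville field, so that $\iota_Z\Omega=\lambda$.

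\medskip

{\em Step 2: the layer.}

\medskip

We have $d\rho=p+h'd\tau$ and $|p|\leq R/|s|$. Where $|s|\geq\eta$, the choice of
$A$ gives $|d\rho|\geq h'|d\tau|/2$. Where $|s|\leq\eta$, \eqref{t2} and
\eqref{err} give
\begin{equation}\label{pxi}
|d\rho|\ \geq\ \bigl|p|_\xi\bigr|\ \geq\ c/|s| ,
\end{equation}
and then also $h'|d\tau|\leq|d\rho|+R/|s|\leq C|d\rho|$. In both cases
\begin{equation}\label{grad}
|d\rho|\geq c\,(h'+1/|s|).
\end{equation}

The sign of $d\rho(Z)$ is the sign of
$\Theta=d\rho\wedge\lambda\wedge\Omega^{n-1}$. Write
$k\omega+h'd\beta=m\varpi$, where $m=1+h'/\sqrt k$. The form $\varpi$ is $k$ times
a convex combination of $\omega$ and $dd^ct$. So it is uniformly bounded, and it
tames $J$ uniformly. Since $d\rho-p$ and $\lambda-q$ are multiples of $d\tau$ and
$\beta$,
\begin{align*}
m^{2-n}\,\Theta=\ &m\,d\rho\wedge\lambda\wedge\varpi^{n-1}\\
&+(n-1)\,h''\,p\wedge q\wedge d\tau\wedge\beta\wedge\varpi^{n-2}.
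\end{align*}

We compare both terms with the volume form of $kg$. By \eqref{err} and
\eqref{grad}, for large $k$ the first term is at least
$$ m\,(c|d\rho|^2-C|d\rho||e|)\ \geq\ c\,(h')^2 . $$
The second term involves only the restrictions of $p$, $q$ and $\varpi$ to the
complex distribution $\xi$. It is at least
$$ h''\Bigl(c\,\bigl|p|_\xi\bigr|^2-C\,\bigl|p|_\xi\bigr|\,|e|\Bigr). $$
Where $|s|\leq\eta$ this is nonnegative, by \eqref{pxi} and \eqref{err}. Where
$|s|\geq\eta$ it is at least $-Ch''|e|^2\geq-C(h')^2/k$, by \eqref{h}. Hence
$d\rho(Z)>0$ on the whole layer for large $k$.

\medskip

{\em Step 3: the rest of $X$.}

\medskip

Here $h=h_0$, the form $dh$ is uniformly bounded, and
$\Omega=k\omega+O(k^{-1/2})$. The vector field dual to $d^c\rho$ under $k\omega$
is the gradient $\nabla\rho$. So wherever
\begin{equation}\label{goal}
|\lambda-d^c\rho|\leq|d\rho|/8 ,
\end{equation}
we have $|Z-\nabla\rho|\leq|d\rho|/2$. This gives $d\rho(Z)\geq|d\rho|^2/2$ and
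$|Z|\leq2|d\rho|$, which is the gradient-like condition.

By \eqref{t1} there is a uniform $\eta_1>0$ such that $|d\rho|\geq c/|s|$ where
$|s|\leq\eta_1$. There \eqref{goal} follows from \eqref{err}.

Put $\rho_0=h_0-\log|s|$, which equals $\rho$ off the layer. On
$\{|s|\geq\eta_1/2\}$ the form $d\rho_0$ is uniformly bounded in $C^2$. By
\eqref{pq}, both $e$ and $d\rho_0+\mathrm{Re}\,(T/s)$ are $O(k^{-1/2})$ in $C^1$
there. Hence $d\rho_0$ is uniformly transverse on this set. Also $|d\rho_0|\geq c$
on $\{|s|\leq\eta_1\}$ and on the layer, the latter by the proof of \eqref{grad}.

The inverse function theorem now gives three conclusions. The critical points
$x_j$ of $\rho$ are nondegenerate. They are uniformly separated from each other,
from the layer and from $\{|s|\leq\eta_1\}$. Finally,
$$ |d\rho(x)|\geq c\,\min\bigl(1,\ \mathrm{dist}(x,\{x_j\})\bigr). $$
In particular (3) holds.

Choose $f$ supported in disjoint balls of uniform radius about the $x_j$, away
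from the layer and from $\{|s|\leq\eta_1\}$, with $df(x_j)=e(x_j)$ and
$\|f\|_{C^2}=O(k^{-1/2})$. A linear function times a cutoff in each ball will do.
With this $f$, the form $\lambda-d^c\rho=e-df$ vanishes at each $x_j$, and it is
$O(k^{-1/2})$ in $C^1$ where $|s|\geq\eta_1$. So \eqref{goal} holds everywhere off
the layer for large $k$. This proves (4).
\end{proof}

\begin{Rem}
By \cite{gp}, the domain $\{\rho\leq N\}$ is deformation equivalent to the total
space of a Lefschetz fibration, in every dimension. If $X$ is a Liouville domain,
then $E$ can be taken trivial and $\Sigma$ is null-homologous relative to the
boundary.
\end{Rem}

\section{Main theorems}

\begin{Thm}\label{main}
Let $(X,\omega)$ be a weak filling of a contact 3-manifold $(Y,\xi)$. There is a
properly embedded surface $\Sigma\subset X$ without closed components, bounded by
a transverse link $L$, with the following properties.
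\begin{itemize}
\item[(1)] The exterior $W$ of $\Sigma$ is a Stein filling of $Y(L,\Sigma)$. In
particular it is a PALF.
\item[(2)] $(X,\omega)$ is deformation equivalent to the closure
$\widehat W=W\cup(\Sigma\times D^2)$.
\item[(3)] If $[\omega]$ is a multiple of a rational class, then $\Sigma$ is
symplectic and $PD[\Sigma]$ is a positive multiple of $[\omega]$ in
$H^2(X;\IR)$.
\end{itemize}
Conversely, the closure of any Stein filling of any graft $Y(L,\Sigma)$ is a weak
filling of $(Y,\xi)$.
\end{Thm}

\begin{proof}
Being a weak filling is an open condition on closed 2-forms. After a small
perturbation, which is not needed in case (3), and a rescaling, we may assume that
$[\omega/2\pi]$ is integral. Choose a compatible $J$ which preserves $\xi$, and
apply Theorem~\ref{weinstein}. The zero set $\Sigma$ satisfies (3). Its boundary
$L$ is positively transverse by part (5) of that theorem.

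For large $N$, the Weinstein domain $W=\{\rho\leq N\}$ is a deformation retract of
$\Int X-\Sigma$, so it is connected. It has no handles of index above $2$, so its
boundary is connected too. Thus $\Int X-\Sigma$ has one end, and $\Sigma$ has no
closed component.

It follows that $E^k$ has a unitary trivialization near $\Sigma$. Choose a tubular
neighborhood $\Sigma\times D$ on which $s$ is the coordinate $re^{i\mu}$. This
frames $L$, and $q+d\mu$ is smooth on $\Sigma\times D$. By the uniqueness of
tubular neighborhoods, an isotopy of $Y$ preserving $L$ carries $L\times D$ to a
standard contact neighborhood with the same framing. In this way a neighborhood of
$Y\cup\Sigma$ in $X$ is identified with one in $V$.

Under this identification $\rho-\rho_V$ is smooth, and so is
$\gamma=u(\lambda+\kappa\,d\mu)$, by Theorem~\ref{weinstein}(2). The restriction of
$\gamma$ to $TY$ is a positive multiple of $d^ct$, so the isotopy just chosen gives
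(A1). Condition (A2) follows from parts (2) and (5). Hence $\lambda$ is admissible.
By Lemma~\ref{connected}, $\bdy W$ is contactomorphic to $Y(L,\Sigma)$.
Interpolating between $\rho$ and $\rho_V$ shows that $W$ is isotopic to the
exterior of $\Sigma$. Deforming its Weinstein structure to a Stein structure
proves (1).

For (2), join $(\lambda,\rho)$ to $(\lambda_V,\rho_V)$ by a path of pairs
$(\lambda_v,\rho_v)$ as in Lemma~\ref{connected}. Fix $N$ large and then $\eps'$
small. By Lemma~\ref{end}, the regions
$$ \bigl(\{\rho_v\geq N\}\cup\Sigma\bigr)\cap\{u\geq\eps'\} $$
form a smooth family of symplectic manifolds. Their outer boundaries are weakly
convex, as in Proposition~\ref{closure}. Gray's theorem identifies their concave
boundaries with $\bdy W$. Glue the same scaled-down copy of $W$ to each of them,
with a piece of the symplectization in between. This gives a family of weak
fillings which ends at $\widehat W$. Its first member is
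$(\{u\geq\eps'\},\Omega)\subset X$, because the backward Liouville flow embeds the
scaled-down copy in $W$.

The forms $(1-v)\Omega+vk\omega$ all tame $J$, and the levels of $t$ near $Y$ are
$J$-convex. Taking $u$ to be a function of $t$ near $Y$, we see that this first
member is deformation equivalent to $(X,\omega)$. The deformation of $W$ to a Stein
domain does not change the deformation class of the closure. This proves (2).

The converse is Proposition~\ref{closure}.
\end{proof}

We can now give the criterion. Orient the curves $a_i$ of Section~\ref{ob} as the
boundary of $P$.

\begin{Thm}\label{criterion}
Let the open book $(S,\psi)$ support a connected contact 3-manifold $(Y,\xi)$.
Consider the following condition.
\begin{itemize}
\item[$(*)$] There is a grafted open book $(F,\Phi)$ over a positive stabilization
of $(S,\psi)$, and a positive stabilization $(F^+,\Phi^+)$ of $(F,\Phi)$, with a
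positive factorization $\Phi^+=D(c_N)\cdots D(c_1)$.
\end{itemize}
Then:
\begin{itemize}
\item[(1)] $(Y,\xi)$ is weakly fillable if and only if $(*)$ holds.
\item[(2)] It is strongly fillable if and only if $(*)$ holds with $[L]=0$ in
$H_1(Y;\IQ)$.
\item[(3)] It is exactly fillable if and only if $(*)$ holds and some homomorphism
$H_1(F^+)\to\IQ$ sends every $c_j$ to $0$ and every $a_i$ to $1$.
\end{itemize}
\end{Thm}

\begin{proof}
We first interpret the homological conditions. Let $W$ be the PALF given by $(*)$.
By Proposition~\ref{openbook} and Theorem~\ref{stein}, it is a Stein filling of
$Y(L,\Sigma)$. The class $PD[\Sigma]\in H^2(\widehat W;\IQ)$ restricts to $PD[L]$
on $Y$. Consider the exact sequence
$$ H^1(W;\IQ)\to H^2(\widehat W,W;\IQ)\to H^2(\widehat W;\IQ). $$
It shows that $PD[\Sigma]=0$ exactly when some class in $H^1(W;\IQ)$ takes the
value $1$ on every meridian of $\Sigma$. These meridians are the curves $-a_i$, and
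$H_1(W)=H_1(F^+)/\langle c_1,\dots,c_N\rangle$. So the extra condition in (3) says
that $PD[\Sigma]=0$.

Now let $(X,\omega)$ be a weak filling of $(Y,\xi)$, and perturb $\omega$ to a
rational class. If the filling is strong, then $[\omega]$ lies in the kernel of
$H^2(X;\IR)\to H^2(Y;\IR)$. This is a rational subspace, and we perturb within it.
If the filling is exact, we do not perturb. Theorem~\ref{main} gives $L$, $\Sigma$
and a Stein filling $W$ of $Y(L,\Sigma)$. Over $\IQ$, we have $[L]=0$ in the strong
case and $PD[\Sigma]=0$ in the exact case.

By Proposition~\ref{openbook}, $Y(L,\Sigma)$ is supported by a grafted open book
over some open book $(\bar P,\bar\phi)$ for $\xi$. This open book and $(S,\psi)$
have a common positive stabilization. Choose the stabilizing arcs away from the
capping disks. They then stabilize $(P,\phi)$ and $(F,\Phi)$ as well, without
changing the framed transverse link or the graft. So we may assume that
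$(\bar P,\bar\phi)$ is a positive stabilization of $(S,\psi)$. Applying
Theorem~\ref{stein} to $W$ gives $(*)$, with the stated extra condition in cases
(2) and (3).

Conversely, assume $(*)$. By Proposition~\ref{closure}, $\widehat W$ is a weak
filling of $(Y,\xi)$ with symplectic class $2\pi\,PD[\Sigma]$. Its symplectic form
is exact near $Y$ in case (2), and exact everywhere in case (3).
Lemma~\ref{collar} completes the proof.
\end{proof}

\begin{Rem}
With $\Sigma$ empty, $(*)$ is the criterion for Stein fillability. The four
notions of fillability therefore correspond to four conditions on one surface,
with homology taken over $\IQ$:
$$ \begin{array}{c|c|c|c}
\mbox{Stein}&\mbox{exact}&\mbox{strong}&\mbox{weak}\\ \hline
\Sigma=\emptyset&[\Sigma]=0&[\bdy\Sigma]=0&\Sigma\mbox{ arbitrary}
\end{array} $$
\end{Rem}

\section{Examples}

\subsection{Example 1}

Suppose that $\Sigma$ is a union of disks. Then $b_i$ is trivial and $\delta_i$ is
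parallel to $a_i$, so $(F,\Phi)=(P,\phi)$. The closure attaches 2-handles along
binding components, as in \cite{ga,e2}.

Take $P$ to be an annulus with core $c$, and cap one boundary component $a$, so
that $Y=S^3$. For $\phi=\mathrm{id}$ we have $W=S^1\times D^3$. The homomorphism of
Theorem~\ref{criterion}(3) exists, and the closure is $D^4$. For $\phi=D(c)$ we
have $W=D^4$. No such homomorphism exists, because $a$ is parallel to the vanishing
cycle. The closure is the blow-up of $D^4$, and $\Sigma$ is a disk meeting the
exceptional sphere once.

\subsection{Example 2}

Let $M\neq S^1\times S^2$ be a closed oriented 3-manifold with a smooth cooriented
taut foliation. By \cite{et}, $M\times[0,1]$ is a weak filling of contact
structures on $M\sqcup-M$. Theorem~\ref{main} gives a properly embedded surface in
$M\times[0,1]$ whose exterior is a PALF. The same holds for McDuff's exact fillings
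with two boundary components \cite{mc}, where the surface is rationally
null-homologous.

In both cases some component of $\Sigma$ must join the two boundary components,
since a PALF has connected boundary. So disks do not suffice in
Theorem~\ref{main}.

\begin{Rem}
In Theorem~\ref{criterion} one is free to change the filling, and we do not know
whether disks suffice there. If they do, then every weakly fillable contact
structure is obtained from a Stein fillable open book by capping off boundary
components.
\end{Rem}

\begin{thebibliography}{99}

\bibitem{ao} S. Akbulut and B. Ozbagci, {\em Lefschetz fibrations on compact Stein
surfaces}, Geom. Topol. 5 (2001), 319--334.

\bibitem{au} D. Auroux, {\em Asymptotically holomorphic families of symplectic
submanifolds}, Geom. Funct. Anal. 7 (1997), 971--995.

\bibitem{bev} K. Baker, J. Etnyre and J. Van Horn-Morris, {\em Cabling, contact
structures and mapping class monoids}, J. Differential Geom. 90 (2012), 1--80.

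\bibitem{bo} J. Bowden, {\em Exactly fillable contact structures without Stein
fillings}, Algebr. Geom. Topol. 12 (2012), 1803--1810.

\bibitem{bhh} J. Breen, K. Honda and Y. Huang, {\em The Giroux correspondence in
arbitrary dimensions}, arXiv:2307.02317.

\bibitem{ce} K. Cieliebak and Y. Eliashberg, {\em From Stein to Weinstein and
back}, AMS Colloquium Publications 59, 2012.

\bibitem{d1} S. Donaldson, {\em Symplectic submanifolds and almost-complex
geometry}, J. Differential Geom. 44 (1996), 666--705.

\bibitem{d2} S. Donaldson, {\em Lefschetz pencils on symplectic manifolds},
J. Differential Geom. 53 (1999), 205--236.

\bibitem{e1} Y. Eliashberg, {\em Unique holomorphically fillable contact structure
on the 3-torus}, Internat. Math. Res. Notices (1996), 77--82.

\bibitem{e2} Y. Eliashberg, {\em A few remarks about symplectic filling},
Geom. Topol. 8 (2004), 277--293.

\bibitem{et} Y. Eliashberg and W. Thurston, {\em Confoliations}, AMS University
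Lecture Series 13, 1998.

\bibitem{ev} J. Etnyre and J. Van Horn-Morris, {\em Monoids in the mapping class
group}, Geom. Topol. Monogr. 19 (2015), arXiv:1504.02106.

\bibitem{ga} D. Gay, {\em Symplectic 2-handles and transverse links},
Trans. Amer. Math. Soc. 354 (2002), 1027--1047.

\bibitem{gh} P. Ghiggini, {\em Strongly fillable contact 3-manifolds without Stein
fillings}, Geom. Topol. 9 (2005), 1677--1687.

\bibitem{g1} E. Giroux, {\em G\'eom\'etrie de contact: de la dimension trois vers
les dimensions sup\'erieures}, Proc. ICM Beijing 2002, Vol. II, 405--414.

\bibitem{g2} E. Giroux, {\em Remarks on Donaldson's symplectic submanifolds},
Pure Appl. Math. Q. 13 (2017), arXiv:1803.05929.

\bibitem{gp} E. Giroux and J. Pardon, {\em Existence of Lefschetz fibrations on
Stein and Weinstein domains}, Geom. Topol. 21 (2017), 963--997.

\bibitem{lvw} S. Lisi, J. Van Horn-Morris and C. Wendl, {\em On symplectic fillings
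of spinal open book decompositions I: Geometric constructions}, arXiv:1810.12017.

\bibitem{lp} A. Loi and R. Piergallini, {\em Compact Stein surfaces with boundary
as branched covers of $B^4$}, Invent. Math. 143 (2001), 325--348.

\bibitem{mnw} P. Massot, K. Niederkr\"uger and C. Wendl, {\em Weak and strong
fillability of higher dimensional contact manifolds}, Invent. Math. 192 (2013),
287--373.

\bibitem{mc} D. McDuff, {\em Symplectic manifolds with contact type boundaries},
Invent. Math. 103 (1991), 651--671.

\bibitem{mo} J.-P. Mohsen, {\em Transversalit\'e quantitative en g\'eom\'etrie
symplectique: sous-vari\'et\'es et hypersurfaces}, Ann. Fac. Sci. Toulouse Math. 28
(2019), arXiv:1307.0837.

\bibitem{nw} K. Niederkr\"uger and C. Wendl, {\em Weak symplectic fillings and
holomorphic curves}, Ann. Sci. \'Ec. Norm. Sup\'er. 44 (2011), 801--853.

\bibitem{pl} O. Plamenevskaya, {\em Contact structures with distinct Heegaard Floer
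invariants}, Math. Res. Lett. 11 (2004), 547--561.

\bibitem{pr} F. Presas, {\em Submanifolds of symplectic manifolds with contact
border}, arXiv:math/0007037.

\bibitem{w1} C. Wendl, {\em Strongly fillable contact manifolds and $J$-holomorphic
foliations}, Duke Math. J. 151 (2010), 337--384.

\bibitem{w2} C. Wendl, {\em Non-exact symplectic cobordisms between contact
3-manifolds}, J. Differential Geom. 95 (2013), 121--182.

\end{thebibliography}

\end{document}
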